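\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\parskip \medskipamount
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\EE}{\mathcal E}
\newcommand{\WW}{\mathcal W}
\newcommand{\RR}{\mathcal R}
\newcommand{\CC}{\mathcal C}
\newcommand{\cL}{\mathcal L}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\com}{\operatorname{com}}
\newcommand{\fu}{\mathrm{full}}
\newcommand{\SRW}{\mathrm{SRW}}
\newcommand{\hit}{t_{\mathrm{hit}}}
\newcommand{\cov}{t_{\mathrm{cov}}}
\newcommand{\rel}{t_{\mathrm{rel}}}
\newcommand{\mix}{t_{\mathrm{mix}}}
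\newcommand{\tsp}{t_{\mathrm{sp}}}
\newcommand{\pif}{\pi_{\mathrm{full}}}
\newcommand{\uk}{\underline{\kappa}}

\begin{document}

\title{\bf A sharp comparison principle for random walk on dynamical percolation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We compare random walk on dynamical percolation, with edge density $p$ and refresh rate $\mu$, to simple random walk on the base graph. On every finite graph the hitting and cover times increase by a factor of at most $C/(p\min\{1,\mu d_{\min}\})$, where $d_{\min}$ is the minimal degree and $C$ is universal. The same factor governs our bounds on mixing times, the spectral gap and the log-Sobolev constant, and it is attained by the hitting and relaxation times of all regular graphs in the subcritical regime. This sharpens the comparison principle of Hermon and Sousi and answers their questions on cover times, return probabilities and $L_\infty$ mixing on transitive graphs. We also prove the conjecture of Peres, Stauffer and Steif that on $\Z_n^d$ the walk mixes in time of order $n^2+1/\mu$ for every supercritical $p$.
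\end{abstract}

\section{Introduction}

We study a model due to Peres, Stauffer and Steif~\cite{PSS}. Let $G=(V,E)$ be a finite connected simple graph with at least two vertices, and let $p\in(0,1)$ and $\mu>0$. The edges are resampled independently at rate $\mu$, each time becoming open (state $1$) with probability $p$ and closed (state $0$) otherwise. At rate $1$ a walker picks a uniform edge at its position and crosses it if it is open. We write $X_t$ for its position and $\eta_t\in\{0,1\}^E$ for the environment. The \emph{full process} $(X_t,\eta_t)$ is a Markov chain, reversible with respect to $\pif=\pi\times\pi_p$, where $\pi(x)=\deg(x)/(2|E|)$ and $\pi_p=\mathrm{Ber}(p)^{\otimes E}$. By SRW we mean the rate $1$ simple random walk on $G$.

The subcritical torus was analysed in~\cite{PSS}, and its cover time was found by Markering~\cite{Mar}. The supercritical phase was studied by Peres, Sousi and Steif~\cite{PSSsuper} and by Gu, Jiang, Peres, Shi, Wu and Yang~\cite{Gu}. For general graphs, Hermon and Sousi~\cite{HS} used regeneration times to compare the full process with SRW, at the cost of a factor $1/(\mu p)$ and some further terms. Here we show that the right factor is
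\[
\kappa=\frac{1}{p\min\{1,\mu d_{\min}\}},
\]
where $d_{\min}$ and $d_{\max}$ denote the extreme degrees of $G$. For $\mu\le1$ we have $\kappa\le 1/(\mu p)$, and the gain can be as large as $d_{\min}$.

We write $\lesssim$, $\gtrsim$ and $\asymp$ for relations that hold up to universal constants, and indicate any other dependence by a subscript. Let $T_y=\inf\{t:X_t=y\}$ and
\[
\hit^{\fu}=\max_{x,y,\eta}\E_{x,\eta}[T_y],\qquad
\cov^{\fu}=\max_{x,\eta}\E_{x,\eta}\big[\max_y T_y\big].
\]
The corresponding quantities for SRW carry the superscript SRW.

It is shown in~\cite[Theorem~1.1]{HS} that $\hit^{\fu}\lesssim_\mu p^{-1}\hit^{\SRW}$, and that for $\mu\le1$ the dependence on $\mu$ can be taken to be $1/\mu$ if the mixing time of the full process is added. Hermon and Sousi asked whether $\cov^{\fu}\lesssim_\mu p^{-1}\cov^{\SRW}$. Our first theorem improves their bound and answers this question.

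\begin{theorem}[Hitting and cover time comparison]\label{thm:hit}
For all $G$, $\mu$ and $p$,
\[
\hit^{\fu}\le 50\,\kappa\,\hit^{\SRW}\qquad\text{and}\qquad \cov^{\fu}\lesssim\kappa\,\cov^{\SRW}.
\]
\end{theorem}

For a chain with kernel $P_t$ and stationary law $m$, let $\mix(\eps)$ be the first time at which $\max_a\|P_t(a,\cdot)-m\|_{\rm TV}\le\eps$, and let $\mix^{(\infty)}(\eps)$ be the first time at which $\max_{a,b}|P_t(a,b)/m(b)-1|\le\eps$. We omit $\eps$ when it equals $1/4$. The Dirichlet form, spectral profile and spectral-profile time of SRW are
\begin{gather*}
\EE_{\SRW}(g)=\frac1{2|E|}\sum_{xy\in E}(g(x)-g(y))^2,\\
\Lambda(r)=\inf\Big\{\frac{\EE_{\SRW}(g)}{\Var_\pi g}:\ g\text{ non-constant},\ \pi(g\ne0)\le r\Big\},\qquad
\tsp(\eps)=\int_{4\pi_*}^{4/\eps}\frac{2\,dr}{r\Lambda(r)},
\end{gather*}
where $\pi_*=\min_x\pi(x)$. For a signed measure $\sigma$ on $V$ put $\|\sigma\|_{2,\pi}^2=\sum_x\sigma(x)^2/\pi(x)$.

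\begin{theorem}[Mixing time comparison]\label{thm:mix}
For all $G,\mu,p$, all $\eps\in(0,1)$ and every initial state $(x,\eta_0)$,
\begin{equation}\label{e:walkmix}
\|\P_{x,\eta_0}(X_t\in\cdot)-\pi\|_{2,\pi}^2\le\eps\qquad\text{for }t\ge \mu^{-1}+12\kappa\,\tsp(\eps).
\end{equation}
For the full process,
\begin{equation}\label{e:fullmix}
\mix^{\fu,(\infty)}(\eps)\lesssim\kappa\,\tsp(\eps)+\frac1\mu\log\frac{|V|}{\eps p(1-p)}.
\end{equation}
If $G$ is vertex-transitive, then
\begin{equation}\label{e:transmix}
\mix^{\fu,(\infty)}\lesssim\kappa\,\mix^{\SRW,(\infty)}+\frac1\mu\log\frac{|V|}{p(1-p)}.
\end{equation}
\end{theorem}

Since $\tsp(\eps)\ge\log(|V|/\eps)$, the bound~\eqref{e:fullmix} contains~\cite[Theorem~1.2]{HS}, which reads $(\mu p)^{-1}\tsp(\eps)+\mu^{-1}|\log(1-p)|$. The bound~\eqref{e:transmix} proves the $L_\infty$ part of the conjecture in~\cite[\S1.1, (5)]{HS}, with a constant that does not depend on the degree.

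Let $\rel$ be the inverse of the spectral gap and let $c_{\rm LS}=\inf_f\EE(f)/\mathrm{Ent}(f^2)$ be the log-Sobolev constant. The next result replaces $1/(\mu p)$ by $\kappa$ in~\cite[Theorem~1.6]{HS} and removes a factor $\log(1/\pi_*)$ from the second term of the minimum there.

\begin{theorem}\label{thm:LS}
For all $G$, $\mu$ and $p$,
\[
\rel^{\fu}\le\max\{12\kappa\,\rel^{\SRW},2/\mu\},\qquad
c_{\rm LS}^{\fu}\gtrsim\min\Big\{\frac{c^{\SRW}_{\rm LS}}{\kappa},\ \frac{\mu}{\log(1/(p(1-p)))}\Big\}.
\]
\end{theorem}

We turn to lower bounds. Let $K_x$ be the open cluster of $x$ and put $\uk=1/(p\min\{1,\mu d_{\max}\})$. On regular graphs $\uk=\kappa$, so the following bounds match the upper bounds above.

\begin{theorem}[Sharpness]\label{thm:lower}
Let $b\ge2$. Suppose either that $\mu d_{\max}\ge1$, or that $p\le1-1/b$ and $\max_x\pi_p(|K_x|)\le b$. Then
\[
\hit^{\fu}\gtrsim_b\uk\,\hit^{\SRW}\qquad\text{and}\qquad\rel^{\fu}\gtrsim_b\uk\,\rel^{\SRW}+\mu^{-1}.
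\]
If $G$ is also vertex-transitive, then the two sides of~\eqref{e:transmix} agree up to a factor depending only on $b$.
\end{theorem}

The model is defined in the same way on infinite graphs. The following answers another question from~\cite[\S1.1]{HS}.

\begin{theorem}[Return probabilities]\label{thm:return}
Let $G$ be an infinite, connected, locally finite, vertex-transitive graph. Let $P_t^{\SRW}(o,o)$ be the return probability of SRW, and let $Q_t(o,o)=\P(X_t=o)$ when $X_0=o$ and $\eta_0\sim\pi_p$. There is $C=C(G,\mu,p)$ such that
\[
P^{\SRW}_{Ct}(o,o)\le Q_t(o,o)\le P^{\SRW}_{t/C}(o,o)\qquad\text{for all }t\ge0.
\]
\end{theorem}

In the supercritical phase $\kappa$ need not be the right factor. For $G=\Z_n^d$, let $\mix^{\rm RW}(\eps)$ be the first time at which the law of $X_t$ is within total variation distance $\eps$ of $\pi$, when $X_0=0$ and $\eta_0\sim\pi_p$. Let $\theta(p)$ be the percolation probability of $\Z^d$. Peres, Stauffer and Steif~\cite{PSS} proved that $\mix^{\rm RW}(\eps)\gtrsim_{d,p,\eps}n^2+1/\mu$ for $\eps<1-\theta(p)$ and large $n$, and conjectured that this is the correct order when $p>p_c(\Z^d)$. In~\cite{PSSsuper} a quenched upper bound $(\log n)^a(n^2+1/\mu)$, for some $a=a(d,p)$, was proved under the assumption $\theta(p)>1/2$. Part (b) below proves the conjecture. Part (c) removes that assumption from the quenched bound and gives $a=1$.

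\begin{theorem}[Supercritical torus]\label{thm:torus}
Let $d\ge2$, $p\in(p_c(\Z^d),1)$ and $G=\Z_n^d$. The following hold for all large $n$, uniformly in $\mu\in(0,1]$.
\begin{itemize}
\item[(a)] $\rel^{\fu}\asymp_{d,p}n^2+1/\mu$ and $\mix^{\fu}\asymp_{d,p}\mix^{\fu,(\infty)}\asymp_{d,p}n^2+(\log n)/\mu$.
\item[(b)] $\mix^{\rm RW}(\eps)\lesssim_{d,p,\eps}n^2+1/\mu$ for every $\eps\in(0,1)$.
\item[(c)] For every $k$ there is $C=C(d,p,k)$ such that for $t=C(n^2+1/\mu)\log n$ and every $\eta_0$, with probability at least $1-n^{-k}$,
\[
\max_x\|\P_{x,\eta_0}(X_t\in\cdot\mid(\eta_s)_{s\ge0})-\pi\|_{\rm TV}\le n^{-k}.
\]
\end{itemize}
\end{theorem}

\subsection{Remarks and open problems}

\noindent(1) \textbf{The role of the degree:} On the hypercube $\{0,1\}^d$ with $p=1/(2d)$, Theorems~\ref{thm:mix} and~\ref{thm:lower} give $\mix^{\fu,(\infty)}\asymp(d+1/\mu)\,d\log d$. The upper bound in~\cite{HS} is $\mu^{-1}d^2\log d$.

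\noindent(2) \textbf{Subcritical hitting times:} It was suggested in~\cite[\S1.1, (3)]{HS} that $\hit^{\fu}\gtrsim(\mu p)^{-1}\hit^{\SRW}$ when cluster sizes have bounded second moment. Theorem~\ref{thm:lower} confirms this for graphs of bounded degree and $p$ bounded away from $1$. For unbounded degrees it is false by Theorem~\ref{thm:hit}: take the complete graph with $p=\mu=1/(2|V|)$.

\noindent(3) \textbf{Spectral profile and hitting times:} Inequality~\eqref{e:dirichlet} below gives $1/\Lambda(r)\le2\min\{r,1\}\hit^{\SRW}$. Hence $\tsp(1/4)\lesssim\hit^{\SRW}$ for every graph, as anticipated in~\cite[\S1.1, (2)]{HS}. With this observation the weaker bound $\hit^{\fu}\lesssim(\mu p)^{-1}\hit^{\SRW}$ can also be deduced from~\cite{HS}.

We have not been able to settle the following. The first is the total variation part of~\cite[\S1.1, (5)]{HS}, and is close to the robustness problem for mixing times studied in~\cite{HK}.

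\begin{question}
Does~\eqref{e:transmix} hold for total variation mixing times on vertex-transitive graphs of bounded degree?
\end{question}

\begin{question}
Is $\cov^{\fu}\gtrsim_b\uk\,\cov^{\SRW}$ under the hypotheses of Theorem~\ref{thm:lower}? Does Theorem~\ref{thm:torus}(b) hold for the worst initial environment?
\end{question}

\section{Overview of our approach}

We compare the full process with a chain on the same state space, in which the walk and the environment move independently. A step across a closed edge can be imitated in three moves: open the edge, cross it, and close it again. This is a path comparison in the sense of Diaconis and Saloff-Coste~\cite{DSCcomp}. The degree enters because the walker tries a given edge at rate $1/\deg(x)$, while the edge opens at rate $\mu p$.

The resulting inequality lets us apply any functional inequality for SRW to the conditional density of $X_t$ given $\eta_t$. It holds for all product measures with edge densities at least $p/2$. We can therefore use the current law of the environment as a reference measure, and need not wait for it to mix. We then follow Nash's method~\cite{DSCnash,GMT}. Time-dependent reference measures were used in this way by Saloff-Coste and Z\'u\~niga~\cite{SZ}, and related hitting time bounds for dynamic graphs appear in~\cite{SaZa}.

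For cover times we apply chaining to local times, as in~\cite{BDNP,DLP}. Since $X$ is not Markovian, we obtain the sub-Gaussian increments from a Feynman--Kac estimate instead of from excursions.

On the supercritical torus, the walk moves satisfy a Sobolev inequality on the giant cluster, and the environment moves transfer it to the whole space. To avoid a factor $\log n$ in Theorem~\ref{thm:torus}(b) we follow a bounded concave functional of the density, and use that the walker lies in the giant cluster with its stationary probability at all times.

\section{The product chain}

Norms of functions are taken with respect to $\pi$ or $\pif$, according to the domain. Let $\cL$ be the generator of the full process. Write $\eta^{e+}$ and $\eta^{e-}$ for $\eta$ with $e$ declared open and closed, and put $\nabla_ef(x,\eta)=f(x,\eta^{e+})-f(x,\eta^{e-})$. For a product measure $\nu=\bigotimes_e\mathrm{Ber}(q_e)$ define
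\[
\EE_\nu(f)=\frac12\sum_{a,b}(\pi\times\nu)(a)\cL(a,b)(f(a)-f(b))^2
=\nu\big[\WW_\eta(f(\cdot,\eta))\big]+\RR_\nu(f),
\]
where the walk moves and the environment moves contribute
\begin{align*}
\WW_\eta(g)&=\frac1{2|E|}\sum_{xy\in E}\eta(xy)(g(x)-g(y))^2,\\
\RR_\nu(f)&=\frac\mu2\sum_{x,e}\pi(x)\big(q_e(1-p)+(1-q_e)p\big)\,\nu\big[(\nabla_ef(x,\cdot))^2\big].
\end{align*}
We drop the subscript when $\nu=\pi_p$, so that $\EE$ is the Dirichlet form of the full process.

\begin{lemma}\label{lem:key}
If $q_e\ge p/2$ for all $e$, then $\nu[\EE_{\SRW}(f(\cdot,\eta))]\le6\kappa\,\EE_\nu(f)$ for all $f$.
\end{lemma}

\begin{proof}[\bf Proof]
Fix $e=xy$ and let $D(\eta)=f(x,\eta)-f(y,\eta)$. Then
\[
D(\eta^{e-})=D(\eta^{e+})-\nabla_ef(x,\eta)+\nabla_ef(y,\eta).
\]
We condition on the state of $e$ and use Cauchy--Schwarz and $\nu[D(\eta^{e+})^2]=q_e^{-1}\nu[\eta(e)D^2]$ to get
\[
\nu[D^2]\le\frac6p\,\nu[\eta(e)D^2]+3(1-q_e)\,\nu\big[(\nabla_ef(x,\cdot))^2+(\nabla_ef(y,\cdot))^2\big].
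\]
Now sum over $e$ and divide by $2|E|$. Since $1/(2|E|)\le\pi(x)/d_{\min}$ for every $x$,
\[
\nu[\EE_{\SRW}(f(\cdot,\eta))]\le\frac6p\,\nu[\WW_\eta(f(\cdot,\eta))]+\frac6{\mu p\,d_{\min}}\RR_\nu(f).\qedhere
\]
\end{proof}

Averaging the lemma with the trivial bound $\EE\ge\RR$ gives
\begin{equation}\label{e:product}
\EE(f)\ge\frac1{12\kappa}\pi_p[\EE_{\SRW}(f(\cdot,\eta))]+\frac12\RR(f).
\end{equation}
The right side is the Dirichlet form of the \emph{product chain}, in which SRW runs at rate $1/(12\kappa)$ and, independently, the edges refresh at rate $\mu/2$.

Let $\Pi f(x)=\pi_p[f(x,\cdot)]$. The environment has spectral gap $\mu$, and $\EE_{\SRW}$ is convex, so
\begin{equation}\label{e:proj}
\mu\|f-\Pi f\|_2^2\le\EE(f)\qquad\text{and}\qquad\EE_{\SRW}(\Pi f)\le6\kappa\,\EE(f).
\end{equation}

Fix $\eta_0$ and let $\nu_t$ be the law of $\eta_t$. It is a product measure with $q_e=p+(\eta_0(e)-p)e^{-\mu t}$, so Lemma~\ref{lem:key} applies to $\nu_t$ for all $t\ge1/\mu$. With $\alpha=\min\{p,1-p\}$ we also have
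\begin{equation}\label{e:env}
\nu_t/\pi_p\le(1+e^{-\mu t}/\alpha)^{|E|}\le\exp(|E|e^{-\mu t}/\alpha).
\end{equation}
In particular $\nu_t\le2\pi_p$ for $t\ge s_0:=\mu^{-1}\log(2|E|/\alpha)$. The walk moves preserve $\pi$ in every environment, so $m_t=\pi\times\nu_t$ satisfies $\dot m_t=m_t\cL$.

\begin{lemma}\label{lem:energy}
Let $W:V\to\R$, viewed as a function of the walk coordinate. Let $\rho_t$ be measures, differentiable in $t$, such that $\dot\rho_t(a)=(\rho_t\cL)(a)+W(a)\rho_t(a)$ whenever $\rho_t(a)\ne0$. Then for $t>0$ the density $u_t=\rho_t/m_t$ satisfies
\[
\frac d{dt}m_t[u_t^2]=-2\EE_{\nu_t}(u_t)+2m_t[Wu_t^2].
\]
\end{lemma}

\begin{proof}[\bf Proof]
The derivative of $\sum_a\rho_t(a)^2/m_t(a)$ is
\[
2\sum_au_t(a)\dot\rho_t(a)-\sum_au_t(a)^2\dot m_t(a)=m_t\big[2u_t\cL u_t-\cL(u_t^2)\big]+2m_t[Wu_t^2].
\]
Finally, $(\cL(u^2)-2u\cL u)(a)=\sum_b\cL(a,b)(u(a)-u(b))^2$.
\end{proof}

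\section{Comparison of hitting and cover times}

Let $\com(x,y)=\E_x^{\SRW}[T_y]+\E_y^{\SRW}[T_x]\le2\hit^{\SRW}$. Dirichlet's principle~\cite[Chapter~3]{AF} states that
\begin{equation}\label{e:dirichlet}
(g(x)-g(y))^2\le\com(x,y)\,\EE_{\SRW}(g)\qquad\text{for all }g:V\to\R.
\end{equation}
The expected return time to a vertex of minimal degree is $1/\pi_*\ge|V|$ in discrete time. So $\hit^{\SRW}\ge|V|-1\ge d_{\min}$, and hence
\begin{equation}\label{e:absorb}
\mu^{-1}\le\kappa\,\hit^{\SRW}.
\end{equation}

\begin{lemma}\label{lem:nash}
Fix an initial state and a vertex $y$. Let $u_t$ be the density with respect to $m_t$ of the law of $(X_t,\eta_t)$, and let $v_t$ be the density of its restriction to $\{T_y>t\}$. For $s>0$ and $t=\mu^{-1}+s$, both $m_t[u_t^2]-1$ and $m_t[v_t^2]$ are at most $6\kappa\,\hit^{\SRW}/s$.
\end{lemma}

\begin{proof}[\bf Proof]
For every $\eta$, the function $g=u_t(\cdot,\eta)$ is non-negative with $\pi(g)=1$. Hence $\pi(g^2)-1\le\max g-\min g$. Likewise $g=v_t(\cdot,\eta)$ has $\pi(g)\le1$ and $g(y)=0$, so $\pi(g^2)\le\max g-\min g$.

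Let $I(t)$ be either of the two quantities, and let $f_t$ be the corresponding density. Jensen's inequality, \eqref{e:dirichlet} and Lemma~\ref{lem:key} give, for $t\ge1/\mu$,
\[
I(t)^2\le2\hit^{\SRW}\,\nu_t[\EE_{\SRW}(f_t(\cdot,\eta))]\le12\kappa\,\hit^{\SRW}\,\EE_{\nu_t}(f_t).
\]
By Lemma~\ref{lem:energy} with $W=0$ we get $I'\le-I^2/(6\kappa\,\hit^{\SRW})$, which integrates to the claim.
\end{proof}

For a finite metric space $(V,\varrho)$, let $\gamma_2(V,\varrho)$ be Talagrand's functional, which is homogeneous of degree one in $\varrho$. We use two results about it. The first is the generic chaining bound~\cite[Theorem~8.5.3 and Remark~8.5.4]{Ver}: if $\P(|Z_x-Z_y|\ge a)\le2\exp(-a^2/\varrho(x,y)^2)$ for all $x\ne y$ and $a>0$, then
\begin{equation}\label{e:chain}
\E\max_{x,y}|Z_x-Z_y|\lesssim\gamma_2(V,\varrho).
\end{equation}
The second is the theorem of Ding, Lee and Peres~\cite[Theorem~1.2]{DLP}:
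\begin{equation}\label{e:DLP}
\cov^{\SRW}\asymp\gamma_2(V,\sqrt{\com})^2.
\end{equation}

Let $t_1=\mu^{-1}+6\kappa\,\hit^{\SRW}$. For $t>0$ define the normalised local times and their truncations by
\[
\ell_x=\frac1{t\,\pi(x)}\int_{t_1}^{t_1+t}\one(X_s=x)\,ds,\qquad Z_x=\min\{\ell_x,1\}.
\]

\begin{lemma}\label{lem:subg}
For every initial state, all $x\ne y$ and all $a>0$,
\[
\P(|Z_x-Z_y|\ge a)\le2\exp\Big(-\frac{ta^2}{72\,\kappa\com(x,y)}\Big).
\]
\end{lemma}

\begin{proof}[\bf Proof]
We may assume $a\le1$. Put $\sigma=a/2$, $r=6\kappa\com(x,y)$ and
\[
W=\frac1r\Big(\frac{\sigma}{1+\sigma}\,\frac{\one_x}{\pi(x)}-\sigma\,\frac{\one_y}{\pi(y)}\Big).
\]
For every $g$ we have $\frac{\sigma}{1+\sigma}g(x)^2-\sigma g(y)^2\le(g(x)-g(y))^2$. So $\pi(Wg^2)\le\EE_{\SRW}(g)/(6\kappa)$ by~\eqref{e:dirichlet}, and Lemma~\ref{lem:key} gives $m_s[Wf^2]\le\EE_{\nu_s}(f)$ for all $f$ and all $s\ge t_1$.

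Apply Lemma~\ref{lem:energy} to the Feynman--Kac measures
\[
\rho_s(\cdot)=\E\Big[\exp\Big(\int_{t_1}^sW(X_{s'})\,ds'\Big);\ (X_s,\eta_s)\in\cdot\Big],\qquad s\ge t_1.
\]
It shows that $m_s[(\rho_s/m_s)^2]$ is non-increasing. At $s=t_1$ this quantity is at most $2$ by Lemma~\ref{lem:nash}. By Cauchy--Schwarz the total mass of $\rho_{t_1+t}$ is at most $\sqrt2$, that is,
\[
\E\exp\Big(\frac tr\Big(\frac{\sigma}{1+\sigma}\ell_x-\sigma\ell_y\Big)\Big)\le\sqrt2.
\]
If $Z_x-Z_y\ge a$, then $\ell_y\le1$ and $\ell_x\ge\ell_y+a$, and therefore
\[
\frac{\sigma}{1+\sigma}\ell_x-\sigma\ell_y\ge\frac{\sigma(a-\sigma\ell_y)}{1+\sigma}\ge\frac{a^2}6.
\]
Markov's inequality and symmetry give $\P(|Z_x-Z_y|\ge a)\le2\sqrt2\,e^{-ta^2/(6r)}$. A probability is at most its square root, and the lemma follows.
\end{proof}

\begin{proof}[\bf Proof of Theorem~\ref{thm:hit}]
Let $t=\mu^{-1}+24\kappa\,\hit^{\SRW}$. By Lemma~\ref{lem:nash},
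\[
\P_{x,\eta_0}(T_y>t)=m_t[v_t]\le m_t[v_t^2]^{1/2}\le1/2
\]
for all $x,y,\eta_0$. The Markov property and~\eqref{e:absorb} give $\hit^{\fu}\le2t\le50\kappa\,\hit^{\SRW}$.

For the cover time, note that $\sum_x\pi(x)\ell_x=1$, so $\max_xZ_x=1$. If some vertex is unvisited at time $t_1+t$, then $\max_{x,y}|Z_x-Z_y|=1$. By Lemma~\ref{lem:subg}, \eqref{e:chain} and~\eqref{e:DLP}, this has probability $\lesssim(\kappa\,\cov^{\SRW}/t)^{1/2}$. For $t=C\kappa\,\cov^{\SRW}$ with $C$ a large universal constant, the probability is at most $1/2$ from every initial state. Hence $\cov^{\fu}\le2(t_1+t)\lesssim\kappa\,\cov^{\SRW}$, using~\eqref{e:absorb} and $\hit^{\SRW}\le\cov^{\SRW}$.
\end{proof}

\section{Proof of Theorem~\ref{thm:mix}}

Let $P_t=e^{t\cL}$ and $H_t(a)=P_t(a,a)/\pif(a)-1$. By reversibility, $H_t(a)$ is the squared $L_2$ distance of $P_{t/2}(a,\cdot)$ from $\pif$, and $\max_aH_t(a)$ is the $L_\infty$ distance from equilibrium at time $t$; see~\cite[Chapter~4]{LP}.

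\begin{proof}[\bf Proof of~\eqref{e:walkmix} and~\eqref{e:fullmix}]
Goel, Montenegro and Tetali~\cite[Lemma~2.1]{GMT} show that every non-constant $g\ge0$ with $\pi(g)=1$ satisfies
\[
\EE_{\SRW}(g)\ge\tfrac12\Var_\pi(g)\,\Lambda(4/\Var_\pi g).
\]
Let $u_t$ be as in Lemma~\ref{lem:nash} and put $I(t)=m_t[u_t^2]-1=\nu_t[\Var_\pi u_t(\cdot,\eta)]\le1/\pi_*$. The environments with $\Var_\pi u_t(\cdot,\eta)\ge I/2$ contribute at least $I/2$ to this average. As $\Lambda$ is non-increasing,
\[
\nu_t[\EE_{\SRW}(u_t(\cdot,\eta))]\ge\tfrac14I\Lambda(8/I).
\]
Lemmas~\ref{lem:key} and~\ref{lem:energy} give $I'\le-I\Lambda(8/I)/(12\kappa)$ for $t\ge1/\mu$. Hence $I(t)\le\eps$ once
\[
t-\frac1\mu\ge12\kappa\int_{8\pi_*}^{8/\eps}\frac{dr}{r\Lambda(r)}.
\]
For $r\ge1$ we have $\Lambda(r)=1/\rel^{\SRW}$, so $\tsp(\eps)\ge2\rel^{\SRW}\log2$. The integral is thus at most $\frac12\tsp(\eps)+\rel^{\SRW}\log2\le\tsp(\eps)$. By Jensen's inequality the left side of~\eqref{e:walkmix} is at most $I(t)$, which proves~\eqref{e:walkmix}.

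The density of $(X_t,\eta_t)$ with respect to $\pif$ is $u_t\nu_t/\pi_p$. Its squared norm is at most $(1+I(t))\max(\nu_t/\pi_p)$. Take
\[
t=\max\Big\{\frac1\mu+12\kappa\,\tsp(\eps/3),\ \frac1\mu\log\frac{6|E|}{\alpha\eps}\Big\}.
\]
By~\eqref{e:env} we get $H_{2t}\le(1+\eps/3)^2-1\le\eps$. Since $\tsp(\eps/3)=\tsp(\eps)+2\rel^{\SRW}\log3\le3\tsp(\eps)$, this proves~\eqref{e:fullmix}.
\end{proof}

Now let $G$ be vertex-transitive. Its automorphisms act on $V\times\{0,1\}^E$, preserve $\pif$ and commute with $P_t$.

\begin{lemma}\label{lem:inv}
Let $s_1=2s_0+\mu^{-1}\log(4|V|^2)$. If $F\ge0$ is invariant under all automorphisms, then $\max P_{s_1}F\le2\pif(F)$.
\end{lemma}

\begin{proof}[\bf Proof]
If $f$ is invariant, then $\Pi f$ is constant, and~\eqref{e:proj} gives $\mu\Var(f)\le\EE(f)$. Since $P_sf$ is also invariant, $\|P_sf-\pif(f)\|_2\le e^{-\mu s}\|f\|_2$.

Next, $P_{s_0}(a,(y,\eta))\le2\pi_p(\eta)=2|V|\pif(y,\eta)$ by~\eqref{e:env}. So $\|P_{s_0}f\|_\infty\le2|V|\,\|f\|_1$ for all $f$. Combining the two estimates,
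\[
\|P_{2s_0+s}F-\pif(F)\|_\infty\le2|V|\,e^{-\mu s}\|P_{s_0}F\|_2\le4|V|^2e^{-\mu s}\pif(F).\qedhere
\]
\end{proof}

\begin{proof}[\bf Proof of~\eqref{e:transmix}]
Convexity of the squared $L_2$ distance gives $H_{t+2s}\le P_sH_t$. The function $H_t$ is non-negative and invariant, with mean $\tr P_t-1$. By Lemma~\ref{lem:inv},
\[
\max H_{t+2s_1}\le2(\tr P_t-1).
\]
Let $0=\lambda_1<\lambda_2\le\dots\le\lambda_{|V|}$ be the eigenvalues of minus the generator of SRW. Those of the product chain are $\lambda_i/(12\kappa)+\mu|S|/2$, for $i\le|V|$ and $S\subseteq E$. By~\eqref{e:product} and the min--max principle,
\[
\tr P_t\le(1+e^{-\mu t/2})^{|E|}\sum_ie^{-t\lambda_i/(12\kappa)}.
\]
By transitivity, $\sum_{i\ge2}e^{-s\lambda_i}$ is the $L_\infty$ distance of SRW at time $s$. It is at most $4^{-3}$ for $s\ge3\mix^{\SRW,(\infty)}$. So for $t=\max\{36\kappa\,\mix^{\SRW,(\infty)},\,2\mu^{-1}\log(64|E|)\}$ we have $\tr P_t\le\frac{65}{64}e^{1/64}\le\frac98$. Hence $\mix^{\fu,(\infty)}\le t+2s_1$.
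\end{proof}

\section{Lower bounds}

As in~\cite[\S7]{HS}, we use test functions that are constant on clusters.

\begin{lemma}\label{lem:J}
Under the hypotheses of Theorem~\ref{thm:lower}, for each $y\in V$ there is a linear map $J$ from functions on $V$ to functions on $V\times\{0,1\}^E$ such that
\[
Jg(y,\cdot)\equiv g(y),\qquad\|Jg\|_2\gtrsim_b\|g\|_2,\qquad\EE(Jg)\lesssim_b\EE_{\SRW}(g)/\uk.
\]
\end{lemma}

\begin{proof}[\bf Proof]
If $\mu d_{\max}\ge1$, take $Jg(x,\eta)=g(x)$, for which $\EE(Jg)=p\,\EE_{\SRW}(g)$.

Otherwise, order $V$ with $y$ first, and let $f(x,\eta)=Jg(x,\eta)$ be the value of $g$ at the first vertex of $K_x(\eta)$. The hypotheses give $pd_{\max}\le b$ and $1-p\ge1/b$. So each vertex is isolated with probability at least $\exp(-pd_{\max}/(1-p))\ge e^{-b^2}$, and $\|f\|_2^2\ge e^{-b^2}\|g\|_2^2$.

Walk moves do not change $f$, so
\[
\EE(f)=\mu(1-p)\sum_{x,e}\pi(x)\,\pi_p\big[\eta(e)(f(x,\eta)-f(x,\eta^{e-}))^2\big].
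\]
For given $x$ and $\eta$ only the bridges of $K_x$ contribute, and there are fewer than $|K_x|$ of them. By Cauchy--Schwarz along an open path, each contributes at most $|K_x|\sum(g(v)-g(w))^2$, where the sum is over the open edges $vw$ of $K_x$. Summing over $x$ and using $\pi(x)\le d_{\max}/(2|E|)$,
\[
\EE(f)\le\frac{\mu d_{\max}}{2|E|}\sum_{vw\in E}(g(v)-g(w))^2\,\pi_p\big[\eta(vw)|K_v|^3\big].
\]
The last expectation is at most $p\,\pi_p[(|K_v|+|K_w|)^3]$. The tree-graph inequality of Aizenman and Newman~\cite{AN} gives $\pi_p[|K_v|^3]\le3(\max_x\pi_p[|K_x|])^5\le3b^5$. Therefore $\EE(f)\le24b^5\mu p\,d_{\max}\,\EE_{\SRW}(g)$.
\end{proof}

\begin{proof}[\bf Proof of Theorem~\ref{thm:lower}]
Choose $y$ with $\E_\pi^{\SRW}[T_y]\ge\hit^{\SRW}/2$, which is possible by~\cite[Lemma~10.2]{LP}. Let $g(x)=\E_x^{\SRW}[T_y]$. Then $\EE_{\SRW}(g)=\pi(g)$ and $\|g\|_2^2\ge\pi(g)^2$, and $Jg$ vanishes on $\{y\}\times\{0,1\}^E$. From a quasi-stationary distribution, the expected hitting time of this set is the inverse of the smallest Dirichlet eigenvalue of its complement~\cite[Chapter~3]{AF}. Hence
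\[
\hit^{\fu}\ge\|Jg\|_2^2/\EE(Jg)\gtrsim_b\uk\,\pi(g)\ge\uk\,\hit^{\SRW}/2.
\]
By Lemma~\ref{lem:J} and the min--max principle, the $i$-th smallest eigenvalue of $-\cL$ is $\lesssim_b\lambda_i/\uk$ for $i\le|V|$. Also $\eta(e)-p$ is an eigenfunction with eigenvalue $\mu$. This gives the bound on $\rel^{\fu}$.

If $G$ is transitive, then $\max H_t\ge\tr P_t-1\ge\sum_{i\ge2}e^{-C(b)t\lambda_i/\kappa}$, so $\mix^{\fu,(\infty)}\gtrsim_b\kappa\,\mix^{\SRW,(\infty)}$. Finally, start with every edge in its less likely state. Then $\nu_t(\eta_0)/\pi_p(\eta_0)\ge1+|E|e^{-\mu t}/(2\alpha)$, so $\mix^{\fu,(\infty)}\ge\mu^{-1}\log(2|E|/\alpha)$.
\end{proof}

\section{Applications: return probabilities and the supercritical torus}

\subsection{Return probabilities}

We compare traces on F\o lner sets. For the stability of return probabilities on groups under comparison of Dirichlet forms, see Pittet and Saloff-Coste~\cite{PSC}.

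\begin{proof}[\bf Proof of Theorem~\ref{thm:return}]
Let $F\subset V$ be finite. Let $A$ and $B$ be minus the generators of the full process and of SRW, killed when the walk leaves $F$. For $A$ we keep only the edges that meet $F$. We use counting measure on $F$ and $\pi_p$ on environments, so both operators are symmetric. The proofs of Lemma~\ref{lem:key} and~\eqref{e:proj} apply to functions that vanish outside $F$, and give
\[
A\ge\frac{B\otimes I}{6\kappa},\qquad A\ge\frac{\Pi B\Pi}{12\kappa}+\frac\mu2(I-\Pi).
\]
Moreover $\Pi A\Pi=pB$ on functions of $x$ alone.

Suppose that $G$ is amenable. Let $\beta_1\le\dots\le\beta_{|F|}\le2$ be the eigenvalues of $B$, with orthonormal eigenfunctions $\phi_i$. The $i$-th smallest eigenvalue of $A$ is at least $\min\{\beta_i/(12\kappa),\mu/2\}\ge c\beta_i$, where $c=\min\{1/(12\kappa),\mu/4\}$. As $\Pi$ has rank $|F|$, the trace of $\Pi e^{-tA}\Pi$ is at most the sum of the $|F|$ largest eigenvalues of $e^{-tA}$. On the other hand, Jensen's inequality gives $\langle\phi_i,e^{-tA}\phi_i\rangle\ge e^{-tp\beta_i}$. Thus
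\[
\tr e^{-ptB}\le\tr(\Pi e^{-tA}\Pi)\le\tr e^{-ctB}.
\]
Each trace is a sum over $x\in F$ of probabilities of being at $x$ without having left $F$. Both walks preserve counting measure. So from a uniform point of $F$ they leave $F$ by time $s$ with probability at most $s|\partial F|/|F|$, where $\partial F$ is the edge boundary. Dividing by $|F|$ and letting $F$ run through a F\o lner sequence, we obtain
\[
P_{pt}^{\SRW}(o,o)\le Q_t(o,o)\le P^{\SRW}_{ct}(o,o).
\]

If $G$ is non-amenable, there is $\gamma>0$ such that $B\ge\gamma$ for every $F$. Then $A\ge\gamma/(6\kappa)$. Letting $F\uparrow V$ gives $P^{\SRW}_t(o,o)\le e^{-\gamma t}$ and $Q_t(o,o)\le e^{-\gamma t/(6\kappa)}$. Both probabilities are at least $e^{-t}$, so
\[
P^{\SRW}_{t/\gamma}(o,o)\le Q_t(o,o)\le P^{\SRW}_{\gamma t/(6\kappa)}(o,o).
\]
Since $P_t^{\SRW}(o,o)$ is non-increasing in $t$, the theorem follows in both cases.
\end{proof}

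\subsection{The supercritical torus}

In this subsection $G=\Z_n^d$, the integer $n$ is large, and all constants may depend on $d$ and $p$. Put $T=n^2+1/\mu$ and $q=2d/(d-1)$. Note that $\kappa\lesssim T$.

We use two facts about the largest cluster $\CC$ of supercritical percolation in the box $[-m,m]^d$. There are constants $c_1,c_2>0$ such that the following hold with probability tending to $1$ as $m\to\infty$.
\begin{itemize}
\item[(i)] $|\CC|\ge\frac12\theta(p)(2m+1)^d$; see~\cite[\S7.4]{Gri}.
\item[(ii)] Every connected $S\subseteq\CC$ with $c_1(\log m)^{d/(d-1)}\le|S|\le|\CC|/2$ is joined to $\CC\setminus S$ by at least $c_2|S|^{1-1/d}$ open edges of the box. This is due to Pete~\cite{Pete}; see also~\cite{MR}.
\end{itemize}
Take $m=\lfloor(n-1)/2\rfloor$, and let $z$ be uniform on $\Z_n^d$ and independent of everything else. Let $\CC=\CC(z,\eta)$ be the largest cluster of $\eta$ in the box $z+[-m,m]^d$ if (i) and (ii) hold there, and let $\CC=\emptyset$ otherwise. We do not use the edges that wrap around the box, and we break ties by a fixed rule relative to $z$.

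For $\eta\sim\pi_p$ the law of $(\eta,\CC)$ is translation invariant. There is a constant $\beta_0>0$ such that $\pi(\CC)\ge\beta_0$ whenever $\CC\ne\emptyset$. Hence $\beta:=\P(x\in\CC)$ does not depend on $x$ and is at least $\beta_0/2$.

\begin{lemma}\label{lem:sob}
Suppose that $\CC\ne\emptyset$. If $h:V\to\R$ and $M$ is a median of $h$ on $\CC$, then
\[
\|(h-M)\one_\CC\|_q^2\lesssim n^2\,\WW_\eta(h).
\]
\end{lemma}

\begin{proof}[\bf Proof]
Let $r=2d/(2d-1)$, and let $\partial S$ be the set of open edges of the box between $S$ and $\CC\setminus S$. We claim that
\[
\pi(S)^{1/r}\lesssim n^{1-d}|\partial S|\qquad\text{for all }S\subseteq\CC\text{ with }|S|\le|\CC|/2.
\]
For connected sets of the sizes covered by (ii), this holds because $\pi(S)^{1/r}\le\pi(S)^{1-1/d}$. For smaller non-empty connected sets it holds because $|\partial S|\ge1$ and $\pi(S)^{1/r}=n^{1/2-d}|S|^{1/r}$. For general $S$ we sum over components.

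Let $\psi$ be the positive or the negative part of $(h-M)\one_\CC$, and let $\phi=\psi^{1+q/2}$, so that $\phi^r=\psi^q$. Applying the claim to the level sets of $\phi$ gives
\[
\|\psi\|_q^{1+q/2}=\|\phi\|_r\le\int_0^\infty\pi(\phi>s)^{1/r}ds\lesssim n^{1-d}\sum_{xy}|\phi(x)-\phi(y)|,
\]
where the sum is over the open edges of the box inside $\CC$. We have $|\phi(x)-\phi(y)|\lesssim(\psi(x)^{q/2}+\psi(y)^{q/2})|h(x)-h(y)|$. By Cauchy--Schwarz the right side above is $\lesssim n\|\psi\|_q^{q/2}\WW_\eta(h)^{1/2}$, and the lemma follows.
\end{proof}

\begin{lemma}\label{lem:poinc}
We have $\Var_{\pif}(f)\lesssim T\,\EE(f)$ for all $f$.
\end{lemma}

\begin{proof}[\bf Proof]
Let $g=\Pi f$. By~\eqref{e:proj} it suffices to bound $\Var_\pi(g)$. Since $q\ge2$, Lemma~\ref{lem:sob} gives
\[
\E\sum_{x,y\in\CC}\pi(x)\pi(y)(f(x,\eta)-f(y,\eta))^2\lesssim n^2\EE(f).
\]
By~\eqref{e:proj}, replacing $f$ by $g$ in this sum costs $O(\EE(f)/\mu)$. Put $D(v)=\|g-g(\cdot+v)\|_2$ and $k(v)=\P(0,v\in\CC)$. By translation invariance we have shown that
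\[
\pi(kD^2)\lesssim T\,\EE(f).
\]
Now $k\le1$ and $\pi(k)=\E[\pi(\CC)^2]\ge\beta^2$, so $\pi(k\ge\beta^2/2)\ge\beta^2/2$. By Markov's inequality, for a large constant $C$ the symmetric set $S=\{v:D(v)^2\le CT\EE(f)\}$ has $\pi(S)\ge\beta^2/4$. It contains $0$. It also contains the unit vectors $e_i$, because $D(e_i)^2\le2d\,\EE_{\SRW}(g)\le12d\kappa\,\EE(f)$.

The Cayley graph generated by $S$ is therefore connected. If $v_0,v_1,\dots$ is a geodesic in it, then the sets $v_{3j}+S$ are disjoint, so its diameter is at most $12/\beta^2$. Since $D$ is subadditive, $D(v)^2\lesssim T\EE(f)$ for all $v$. Finally, $2\Var_\pi(g)=\pi(D^2)$.
\end{proof}

\begin{proof}[\bf Proof of Theorem~\ref{thm:torus}(a)]
Lemma~\ref{lem:poinc} gives $\rel^{\fu}\lesssim T$. Testing with functions of $x$ alone and of $\eta$ alone gives $\rel^{\fu}\gtrsim T$. The mixing time $\mix^{\fu}$ is at least $\rel^{\fu}\log2$. It is also at least the mixing time of the environment, a product of $dn^d$ two-state chains, which is of order $(\log n)/\mu$. It remains to bound $\mix^{\fu,(\infty)}$ from above.

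Fix an initial state, and let $u=u_t$ now denote the density of $(X_t,\eta_t)$ with respect to $\pif$. Let $I(t)=\|u_t\|_2^2$ and $t\ge s_0$. By~\eqref{e:env}, $\pi(u(\cdot,\eta))\le2$ for every $\eta$, and so $I\le2n^d$.

If $\CC\ne\emptyset$, a median $M$ of $u(\cdot,\eta)$ on $\CC$ is at most $4/\beta_0$. Thus $\psi=(u(\cdot,\eta)-M)\one_\CC$ has $\|\psi\|_1\lesssim1$. H\"older's inequality gives $\|\psi\|_2\le\|\psi\|_1^{1-\vartheta}\|\psi\|_q^{\vartheta}$ with $\vartheta=d/(d+1)$. By Lemma~\ref{lem:sob} and Jensen's inequality,
\[
\E\,\pi(u^2\one_\CC)\lesssim1+(n^2\EE(u))^{\vartheta},
\]
where the expectation is over $z$ and $\eta\sim\pi_p$. Moreover,
\[
\beta\|\Pi u\|_2^2=\E\,\pi((\Pi u)^2\one_\CC)\le2\E\,\pi(u^2\one_\CC)+2\|u-\Pi u\|_2^2.
\]
Together with~\eqref{e:proj} this yields
\[
I\le C_0\big(1+(n^2\EE(u))^{\vartheta}+\EE(u)/\mu\big)
\]
for a constant $C_0$. While $I\ge2C_0$ we therefore have
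\[
-I'=2\EE(u)\gtrsim\min\{\mu I,\ n^{-2}I^{1+1/d}\}.
\]
Hence $I$ falls to $2C_0$ within a further time of order at most
\[
\int_1^{2n^d}\Big(\frac1{\mu s}+\frac{n^2}{s^{1+1/d}}\Big)ds\lesssim\frac{\log n}\mu+n^2.
\]
By Lemma~\ref{lem:poinc}, after another $O(T)$ time units $\|u_t-1\|_2^2\le1/4$. This holds for every initial state, so $\mix^{\fu,(\infty)}\le2t$.
\end{proof}

\begin{proof}[\bf Proof of Theorem~\ref{thm:torus}(b)]
Let $X_0=0$ and $\eta_0\sim\pi_p$, and let $u_t$ be the density of $(X_t,\eta_t)$ with respect to $\pif$. It is positive for $t>0$, and $\pi(u_t(\cdot,\eta))=1$ for every $\eta$. Put $h_t=u_t^{1/q}$ and $a=2/q=1-1/d$. Writing differences as integrals and applying Cauchy--Schwarz gives, for $r,s>0$,
\[
(s^{a/2}-r^{a/2})^2\le\frac{a^2}{4(1-a)}(s-r)(r^{a-1}-s^{a-1}).
\]
It follows that
\[
\frac d{dt}\pif(u_t^a)=a\,\pif(u_t^{a-1}\cL u_t)\ge\frac{4(1-a)}a\,\EE(h_t).
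\]
Since $0\le\pif(u_t^a)\le1$, we get $\int_0^\infty\EE(h_t)\,dt\le(d-1)/4$. So for any $L\ge1$ there is $t\in(0,LT]$ with $\EE(h_t)\le d/(LT)$. Fix this $t$, and write $h=h_t$ and $\bar h=\pif(h)\le1$. By Lemma~\ref{lem:poinc}, $\|h-\bar h\|_2^2\lesssim1/L$. We will show that $\bar h$ is close to $1$.

Let $Y=\|(h(\cdot,\eta)-\bar h)\one_\CC\|_q$, a function of $z$ and $\eta$. If $\CC\ne\emptyset$ and $M$ is a median of $h(\cdot,\eta)$ on $\CC$, then
\[
\tfrac12\beta_0(M-\bar h)^2\le\pi\big((h(\cdot,\eta)-\bar h)^2\big).
\]
Lemma~\ref{lem:sob} now gives
\[
\E[Y^2]\lesssim n^2\EE(h)+\|h-\bar h\|_2^2\lesssim1/L.
\]
Also $Y\le2$, because $\|h(\cdot,\eta)\|_q=1$. Hence $\E[Y^q]\lesssim1/L$.

By translation invariance, $\P(X_t\in\CC(z,\eta_t))$ does not depend on the starting vertex of the walk. Averaging over that vertex makes the full process stationary, so this probability equals $\beta$. In other words, $\E\,\pi(h^q\one_\CC)=\beta=\E\,\pi(\CC)$. Minkowski's inequality gives
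\[
\beta^{1/q}\le\bar h\,\beta^{1/q}+\E[Y^q]^{1/q},
\]
and so $1-\bar h\lesssim L^{-1/q}$.

Finally, $\pif(\sqrt{u_t})\ge\bar h^{q/2}$ by Jensen's inequality, and therefore
\[
\|u_t-1\|_1\le2\|\sqrt{u_t}-1\|_2\le2\sqrt{2-2\bar h^{q/2}}.
\]
This is at most $\eps$ if $L$ is large in terms of $d,p,\eps$. The total variation distance of the full process from equilibrium is non-increasing, and it dominates that of the walk. So the walk is within $\eps$ of $\pi$ at all times after $LT$.
\end{proof}

\begin{proof}[\bf Proof of Theorem~\ref{thm:torus}(c)]
Let $X$ and $X'$ be conditionally independent walks in the same evolving environment, both started at $x$. The chain $(X,X',\eta)$ is reversible with respect to $\pi\times\pi\times\pi_p$. For any $f(x,x',\eta)$ we have
\[
\Var(f)\le\E_{x'}\Var_{x,\eta}(f)+\E_x\Var_{x',\eta}(f).
\]
Applying Lemma~\ref{lem:poinc} to each term shows that this chain has relaxation time $O(T)$. By~\eqref{e:env} its density at time $s_0$ is at most $2n^{2d}$. Hence, for some $c>0$ and all $t\ge s_0$,
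\[
\E\big\|\P(X_t\in\cdot\mid(\eta_s)_{s\ge0})-\pi\big\|_{2,\pi}^2=n^d\,\P(X_t=X_t')-1\le2n^{2d}e^{-c(t-s_0)/T}.
\]
Since $s_0\lesssim(\log n)/\mu$, the claim follows from Markov's inequality and a union bound over $x$.
\end{proof}

\section{Log-Sobolev constant}

\begin{proof}[\bf Proof of Theorem~\ref{thm:LS}]
The full process and the product chain have the same stationary law. By~\eqref{e:product}, the spectral gap and the log-Sobolev constant of the former are at least those of the latter. For a product chain, each of these is the minimum of the corresponding constants of the factors~\cite[Lemma~3.2]{DSClog}. The walk factor has constants $1/(12\kappa\,\rel^{\SRW})$ and $c^{\SRW}_{\rm LS}/(12\kappa)$. Each edge has spectral gap $\mu/2$ and, by~\cite[Appendix]{DSClog}, log-Sobolev constant
\[
\frac\mu2\cdot\frac{1-2\alpha}{\log((1-\alpha)/\alpha)}\asymp\frac{\mu}{\log(1/(p(1-p)))},
\]
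where the left side is defined by continuity at $\alpha=1/2$.
\end{proof}

\end{document}
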